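\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\begin{document}
\title{\textbf{Unweighted simplicial spanning trees}\\ \textbf{and their entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the number of spanning trees of a simplicial complex, counted without the usual torsion weights, has an exponential growth rate along every locally convergent sequence of complexes, and that a uniformly chosen tree has a local limit. This extends Lyons' tree entropy theorem to all dimensions. The corresponding statement for the weighted count is false. We also compute the rate when the limit is a regular arboreal complex, and thereby enumerate the spanning trees of random Steiner complexes.
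\end{abstract}

\section{Introduction}

One of the best known uses of random walks is the counting of spanning trees. Kirchhoff's theorem expresses their number through the spectrum of the Laplacian, and return probabilities describe this spectrum. In this way Kesten's spectral measure of the regular tree \cite{Ke59} leads to McKay's formula for regular graphs of large girth \cite{McK83}. The general statement is due to Lyons \cite{Ly05}: along a locally convergent sequence of connected graphs of bounded average degree, the number of spanning trees has an exponential growth rate. This rate, the \emph{tree entropy}, depends only on the limit.

Each ingredient of this picture has a counterpart for simplicial complexes. Spanning trees were defined by Kalai \cite{Ka83}, see also \cite{DKM09}. Random walks governed by the high-dimensional Laplacian were constructed in \cite{PR12,Ro14}, and in \cite{Ro14} Rosenthal found the spectral measure of the arboreal complex $T_k^d$, which replaces the regular tree. However, the high-dimensional matrix-tree theorem does not count trees. It counts each tree with a weight, the squared order of the torsion in its homology, and this weight may be exponentially large.

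Most of what is known concerns the weighted trees. They form a determinantal process \cite{Ly09}, and the entropy of such processes is continuous under local convergence by a theorem of M\'esz\'aros \cite{Me20}. Their torsion in complexes of growing degree is studied in \cite{MP26}. Rosenthal and Tenenbaum \cite{RT23} used the spectral measure of $T_k^d$ to find the weighted count in random Steiner complexes. For the actual number of trees there is no determinantal formula. Linial and Peled \cite{LP19} gave bounds for the complete complex, and these differ by an exponential factor.

Moreover, Lyons' theorem fails for the weighted count (Example \ref{exa:telescope}). The obstruction comes from very small eigenvalues, as in L\"uck's determinant approximation conjecture, which was recently disproved by Kammeyer \cite{Kam26}. In this paper we show that the theorem holds in every dimension once the weights are removed. No assumption on the spectral gap, the degrees or the limit is needed.

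\subsection{The model}

Let $X$ be a finite $d$-dimensional complex and let $X^j$ be its set of $j$-cells. A \emph{spanning tree} of $X$ is a set $T\subset X^d$ whose boundaries form a basis of the space $B_{d-1}(X;\mathbb Q)$ of boundaries. If $H_{d-1}(X;\mathbb Q)=0$, these are the simplicial spanning trees of \cite{Ka83,DKM09}. Otherwise they are often called spanning forests. We write $\kappa(X)$ for their number.

Orient the $d$-cells arbitrarily and let $\Delta(\tau,\tau')=\langle\partial\tau,\partial\tau'\rangle$ be the lower Laplacian. Two $d$-cells are neighbors if they share a $(d-1)$-face. The \emph{$R$-ball} around $\tau$ is the restriction of $\Delta$ to the cells within distance $R$ of $\tau$. It is rooted at $\tau$ and considered up to relabeling and reorientation.

\begin{defn}\label{def:local}
A sequence $(X_n)$ \emph{converges locally} if $|X_n^d|\to\infty$ and, for every $R$, the law of the $R$-ball around a uniformly chosen $d$-cell converges to a probability measure on the countable set of finite balls. A bounded function $f(X,S,\tau)$ of a complex, a set $S\subset X^d$ and a cell $\tau\in X^d$ is \emph{local} if, for some $R$, it depends only on the $R$-ball around $\tau$ with the cells of $S$ marked.
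\end{defn}

For pure complexes of bounded degree, local convergence follows from the usual Benjamini--Schramm convergence.

\subsection{Main results}

Our first result is the existence of tree entropy.

\begin{thm}\label{thm:entropy}
If the $d$-complexes $X_n$ converge locally, then
\[
\lim_{n\to\infty}\frac{\log\kappa(X_n)}{|X_n^d|}
\]
exists and depends only on the local limit.
\end{thm}

For example, let $X$ be a finite complex whose fundamental group is infinite and residually finite. Then the number of spanning trees has the same growth rate along every tower of finite normal covers that exhausts the universal cover.

The second result says that the uniform spanning tree itself has a limit. For graphs this kind of statement goes back to Pemantle \cite{Pe91}. For $d\ge2$ the uniform measure is in general not determinantal.

\begin{thm}\label{thm:limit}
Let $X_n$ converge locally and let $T_n$ be a uniformly chosen spanning tree of $X_n$. For every local function $f$ there is a number $\langle f\rangle$, and for every $\varepsilon>0$ there is $c>0$, such that for all large $n$
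\[
P\Bigg(\bigg|\frac1{|X_n^d|}\sum_{\tau\in X_n^d}f(X_n,T_n,\tau)-\langle f\rangle\bigg|>\varepsilon\Bigg)\le e^{-c|X_n^d|}.
\]
Both $\langle f\rangle$ and $c$ depend on the sequence only through its local limit.
\end{thm}

Next we compute the entropy of the $k$-regular arboreal complex $T_k^d$ \cite{PR12}. In this complex each $(d-1)$-cell lies in $k$ cells of dimension $d$, and the incidence graph between $(d-1)$-cells and $d$-cells is a tree. Let
\[
\xi_{d,k}=\frac{(k-1)^{k-1}}{(k-d-1)^{\frac k{d+1}-1}\,k^{k-1-\frac k{d+1}}}
\]
be the constant found in \cite{RT23} for the weighted count. For $d=1$ it is McKay's constant.

\begin{thm}\label{thm:arboreal}
Let $d\ge2$ and $k\ge d+2$. Put $g(x)=(1+x)^k-1-kx$, let $u$ be the unique positive solution of $ug'(u)=(d+1)g(u)$, and define
\[
\eta_{d,k}=\frac{\xi_{d,k}}{\left(1-\frac{(k-d-1)u}{d+1}\right)\left(1+\frac{du}{d+1}\right)^{k-2}}.
\]
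If $X_n$ converges locally to $T_k^d$, then
\[
\kappa(X_n)=\left(\eta_{d,k}+o(1)\right)^{\frac{d+1}k|X_n^d|}.
\]
Furthermore, $\eta_{d,k}<\xi_{d,k}$.
\end{thm}

For a $k$-regular complex the exponent is the number of $(d-1)$-cells. When $d=2$ and $k=4$ one has $u=\sqrt6$ and $\eta_{2,4}\approx2.106$, while $\xi_{2,4}\approx2.679$.

A random Steiner complex on $n$ vertices consists of the complete $(d-1)$-skeleton and the union of $k$ independent uniform $(n,d)$-Steiner systems. By \cite{RT23} it converges locally in probability to $T_k^d$, and its weighted count is $(\xi_{d,k}+o(1))^{\binom nd}$ if $k>4d^2+d+2$. This gives:

\begin{cor}
For $d\ge2$ and $k\ge d+2$, a random Steiner complex has $(\eta_{d,k}+o(1))^{\binom nd}$ spanning trees with high probability. If $k>4d^2+d+2$, then with high probability the average of $|H_{d-1}(T;\mathbb Z)|^2$ over these trees is $(\xi_{d,k}/\eta_{d,k}+o(1))^{\binom nd}$.
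\end{cor}

The following standard construction shows that Theorem \ref{thm:entropy} has no weighted version.

\begin{example}\label{exa:telescope}
Fix a triangulation of the mapping cylinder of a degree two map of the circle, with both end circles of the same length. Glue $n$ copies in a row and attach a disc to one end. Either choice of end gives a complex with exactly one spanning tree, and the two sequences have the same local limit. But $|H_1|$ equals $2^n$ for one choice and $1$ for the other. Thus $\sum_T|H_1(T;\mathbb Z)|^s$ has a locally determined growth rate only for $s=0$.
\end{example}

To prove Theorems \ref{thm:entropy} and \ref{thm:limit}, we replace the condition ``$S$ is a tree'' by a small power of a regularized minor of $\Delta$. Since the minors of $\Delta$ are integers, this changes the entropy very little. The same use of integrality underlies L\"uck's approximation theorem \cite{Lu94}. Fractional powers of minors are log-concave by a theorem of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV24}. An inequality of Cryan, Guo and Mousa \cite{CGM21} then shows that a finite range particle system on the $d$-cells comes close to the new measure in bounded time.

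\begin{rem}
The argument uses rational coefficients, and we make no claim about trees over finite fields. We also do not obtain a formula for the entropy of a general limit.
\end{rem}

\subsection{Structure of the paper}

Section \ref{sec:notation} sets up the notation and states the results that we quote. Section \ref{sec:process} studies the particle system. Theorems \ref{thm:entropy} and \ref{thm:limit} are deduced in Section \ref{sec:entropy}, and Theorem \ref{thm:arboreal} is proved in Section \ref{sec:arboreal}. Two elementary claims are verified in the appendix.

\section{Notation and some useful facts}\label{sec:notation}

It is convenient to work with arbitrary integer vectors in place of boundaries of cells. We introduce this setting first, and then recall the facts that we need about determinants, exchange walks and sparse random matrices.

\subsection{Systems of integer vectors}

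Fix $K\ge1$. A \emph{system} is a finite family $A=(v_e)_{e\in E}$ of integer vectors with $\|v_e\|^2\le K$. We write $N=|E|$, and $\Delta$ for the Gram matrix. The rank of $(v_e)_{e\in S}$ is $\rk(S)$, and $M_S$ is the principal submatrix of a matrix $M$ indexed by $S$. A \emph{basis} is a maximal independent subset of $E$, and $\kappa(A)$ is the number of bases. The Hamming distance from $S$ to the nearest basis is
\begin{equation}\label{eq:dist}
\dist(S)=|S|-2\rk(S)+\rk(E).
\end{equation}

Distinct elements $e,e'$ are neighbors if $\Delta(e,e')\ne0$. Definition \ref{def:local} then applies to systems, and we prove Theorems \ref{thm:entropy} and \ref{thm:limit} in this generality.

A quantity $F(A)$, defined on some class of systems, is \emph{estimable} if $F(A_n)/N_n$ converges for every locally convergent sequence in the class. By interlacing two sequences, the limit depends only on the local limit. Sums $\sum_ef(A,e)$ of local functions are estimable. So is any quantity which, for every $\varepsilon>0$, is within $\varepsilon N$ of an estimable one.

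Let $A^{[\ell]}$ be obtained from $A$ by replacing with zero each vector that has more than $\ell$ neighbors. Its degrees are at most $\ell$, and its $R$-balls are determined by the $(R+1)$-balls of $A$. Hence if $A_n$ converges locally, so does $A_n^{[\ell]}$. For each $R$, the limiting proportion of elements within distance $R$ of a replaced vector tends to zero as $\ell\to\infty$.

\subsection{Determinants and rank}

For $0<a<1$ put
\[
L=aI+a^{-1}\Delta .
\]
If the degrees are at most $\ell$, then the spectrum of every $L_S$ lies in $[a,\Lambda]$, where $\Lambda=a+K(\ell+1)/a$.

\begin{lem}\label{lem:det}
\begin{enumerate}
\item For every $S\subset E$,
\[
a^{\dist(S)}\le a^{\rk(E)}\det L_S\le(K+1)^Na^{\dist(S)}.
\]
\item Given $a,\ell$ and $\varepsilon>0$, there is a local function $f$ such that $|\log\det L_S-\sum_ef(A,S,e)|\le\varepsilon N$ for all systems of degree at most $\ell$ and all $S$.
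\item The rank $\rk(E)$ is estimable.
\end{enumerate}
\end{lem}

Part (3) is L\"uck's theorem \cite{Lu94} in the form given by Elek \cite{El10}.

\begin{proof}
We have $\det L_S=a^{|S|-2\rk(S)}\prod(\lambda+a^2)$, where $\lambda$ runs over the nonzero eigenvalues of $\Delta_S$. The product $\prod\lambda$ is a positive integer, and $\prod(\lambda+a^2)\le\det(I+\Delta_S)\le(K+1)^N$ by Hadamard's inequality. This proves (1).

For (2), write $\log\det L_S=\sum_{e\in S}(\log L_S)(e,e)$ and approximate the logarithm uniformly on $[a,\Lambda]$ by a polynomial.

Taking $S=E$ in (1) and (2), dividing by $\log a$ and letting $a\to0$ gives (3) for bounded degrees. Passing to $A^{[\ell]}$ changes the rank by at most the number of replaced vectors, so the general case follows.
\end{proof}

\subsection{The exchange walk}

Let $\pi$ be a probability measure on the $j$-element subsets of a finite set. Its \emph{exchange walk} deletes a uniformly chosen element of the current set. It then moves to a $j$-element set containing the remaining elements, chosen with probability proportional to $\pi$. Denote the kernel of the walk by $\mathsf P$.

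We write $\Ent_\pi f=E_\pi[f\log f]-E_\pi[f]\log E_\pi[f]$. Relative entropy is denoted by $\KL(\nu\|\pi)=\Ent_\pi(\nu/\pi)$ and Shannon entropy by $H(\nu)$.

\begin{thm}[\cite{ALOV24,CGM21}]\label{thm:mlsi}
Suppose that $\pi$ is uniform on the bases of a matroid of rank $j$, or that $\pi(U)$ is proportional to $(\det M_U)^\alpha$ for a positive definite matrix $M$ and some $0\le\alpha\le1$. Then for every $f>0$
\[
\Ent_\pi f\le\frac j2\sum_{U,U'}\pi(U)\mathsf P(U,U')\big(f(U)-f(U')\big)\log\frac{f(U)}{f(U')}.
\]
\end{thm}

Indeed, both kinds of measures are strongly log-concave by \cite{ALOV24}, where fractional powers are treated in Theorem 1.7. The inequality for strongly log-concave measures is \cite[Theorem 1]{CGM21}.

\subsection{Sparse random matrices}

The following special case of the rank formula of Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien is used only in Section \ref{sec:arboreal}.

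\begin{thm}[{\cite[Theorem 1.1]{CEGHR23}}]\label{thm:rank}
Let $m\ge3$ and let $Q$ be the generating function of a finitely supported law on $\mathbb N$ with mean $m$. For $n$ divisible by $m$, take $n$ left vertices with independent degrees of this law, and a Poisson$(n)$ number of right vertices of degree $m$. Condition on the two degree sums being equal, and choose a simple bipartite graph with these degrees uniformly. Then the rational rank of its biadjacency matrix, divided by $n$, converges in probability to $1-\max_{[0,1]}\Psi$, where
\begin{equation}\label{eq:Psi}
\Psi(z)=Q(1-z^{m-1})-1+mz^{m-1}-(m-1)z^m .
\end{equation}
\end{thm}

\section{The birth and death process}\label{sec:process}

Throughout this section $a$ and $\ell$ are fixed, and all systems have degree at most $\ell$. For $0\le\alpha\le1$ define a probability measure on all subsets of $E$ by
\[
\mu(S)=\mu_\alpha(S)=\frac{(\det L_S)^\alpha}{Z_\alpha},\qquad Z_\alpha=\sum_{S\subset E}(\det L_S)^\alpha .
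\]
Think of $S$ as a set of particles. The measure $\mu$ is reversible for the process in which each particle dies at rate one and a particle is born at $e\notin S$ at rate
\begin{equation}\label{eq:rate}
b(S,e)=\frac{\mu(S+e)}{\mu(S)}=\Big(L_{S+e}^{-1}(e,e)\Big)^{-\alpha}\in[a,\Lambda].
\end{equation}
Our goal is the following.

\begin{prop}\label{prop:local}
For every $0\le\alpha\le1$ and every local function $f$, the quantities $E_\mu\big[\sum_ef(A,S,e)\big]$ and $\log Z_\alpha$ are estimable.
\end{prop}

\subsection{An entropy inequality}

A function of $S$ is called $1$-Lipschitz if adding one element changes it by at most one. It will be important that the constants in the next lemma do not depend on $a$, $\ell$ or $\alpha$.

\begin{lem}\label{lem:entropy}
\begin{enumerate}
\item For every $f>0$,
\[
\Ent_\mu f\le\sum_S\sum_{e\in S}\mu(S)\big(f(S)-f(S-e)\big)\log\frac{f(S)}{f(S-e)}.
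\]
\item Let $F$ be $1$-Lipschitz and $0<\beta\le1$. Then
\[
\mu\big(|F-E_\mu F|\ge4\beta N\big)\le2e^{-2\beta^2N},
\]
and $|E_\nu F-E_\mu F|\le3\beta N$ whenever $\KL(\nu\|\mu)\le\beta^2N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Add $2j$ auxiliary elements to $E$. Apply Theorem \ref{thm:mlsi} to $j$-element sets, the matrix $M=L\oplus I_{2j}$ and the function $U\mapsto f(U\cap E)$. We let $j\to\infty$ with the system fixed.

The law of $S=U\cap E$ is proportional to $\mu(S)\binom{2j}{j-|S|}$, so it tends to $\mu$. After a deletion there are more than $j$ vacant auxiliary elements, each of weight one. The vacant elements of $E$ have total weight at most $\Lambda N$. Thus one step takes $S$ to $S-e$ with probability $(1+o(1))/j$, and replaces an element of $E$ by another one with probability $O(j^{-2})$. By reversibility, the steps from $S-e$ to $S$ contribute the same amount to the inequality as the steps from $S$ to $S-e$. The limit of the inequality is (1).

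(2) We use Herbst's argument. Since $(1-e^{-x})x\le2x^2$ for $|x|\le1$, part (1) gives $\Ent_\mu e^{\beta F}\le2\beta^2N\,E_\mu e^{\beta F}$. This says that the derivative of $\beta^{-1}\log E_\mu e^{\beta F}$ is at most $2N$. Hence
\[
\log E_\mu e^{\beta(F-E_\mu F)}\le2\beta^2N,
\]
and the same holds for $-F$. The first assertion follows from Markov's inequality. The second follows from $E_\nu G\le\KL(\nu\|\mu)+\log E_\mu e^G$ with $G=\pm\beta(F-E_\mu F)$.
\end{proof}

\subsection{A finite range approximation}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $0<\zeta\le\frac12$. The series $L_U^{-1}=\Lambda^{-1}\sum_{i\ge0}(I-L_U/\Lambda)^i$ converges uniformly over all systems and all $U$. Truncating it in (\ref{eq:rate}) gives a local function $\tilde b$ with $|\tilde b/b-1|\le\zeta$. Let $\nu_t$ be the law at time $t$ of the process with death rate one and birth rates $\tilde b$, started from the empty set. Put $D(t)=\KL(\nu_t\|\mu)$, so that $D(0)=\log Z_\alpha\le N\log(2\Lambda)$.

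For $t>0$ and a pair $(S,e)$ with $e\notin S$, write $x=\nu_t(S)b(S,e)$ and $y=\nu_t(S+e)$. With sums taken over all such pairs,
\[
D'(t)=-\sum\Big(\frac{\tilde b}{b}\,x-y\Big)\log\frac xy,\qquad D(t)\le\sum(x-y)\log\frac xy .
\]
The inequality is Lemma \ref{lem:entropy}(1) for $f=\nu_t/\mu$. Now $x|\log\frac xy|\le(x-y)\log\frac xy+x+y$ for all $x,y>0$, and $\sum(x+y)\le2\Lambda N$. Therefore $D'\le-\frac12D+2\zeta\Lambda N$, which gives
\[
D(t)\le\big(e^{-t/2}\log(2\Lambda)+4\zeta\Lambda\big)N .
\]
Given $\beta\in(0,1]$, we can thus choose $\zeta$ and $t$, independently of the system, with $D(t)\le\beta^2N$.

Since the degrees are bounded, $F(S)=\sum_ef(A,S,e)$ is $C$-Lipschitz for a constant $C=C(f,\ell)$. By Lemma \ref{lem:entropy}(2), $|E_{\nu_t}F-E_\mu F|\le3C\beta N$. So it suffices to show that $E_{\nu_t}F$ is estimable for fixed $\zeta$ and $t$.

Construct the process from independent Poisson clocks of rate $2\Lambda$ at the elements, with a uniform random mark attached to each ring. An update at $e$ reads only the mark and a ball of fixed radius $R$ around $e$. The state of $e$ at time $t$ is determined by the clocks and the system in its $(i+1)R$-ball, unless there is a chain of $i$ rings at decreasing times that starts at $e$ and has steps of length at most $R$. The expected number of such chains is at most $(2\Lambda t(\ell+1)^R)^i/i!$, which tends to zero. Hence $E_{\nu_t}f(A,S,e)$ is a uniform limit of local functions of $(A,e)$. This proves the first assertion.

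For the second, write
\[
\log Z_\alpha=N\log2+\int_0^\alpha E_{\mu_s}\big[\log\det L_S\big]\,ds .
\]
For each $s$ the integrand is estimable, by the first assertion and Lemma \ref{lem:det}(2). Its absolute value is at most $N\log(\Lambda/a)$, so dominated convergence applies.
\end{proof}

\section{Tree entropy}\label{sec:entropy}

We now compare the uniform measure on bases with the measures of the previous section.

\begin{lem}\label{lem:compare}
Let $A_n$ converge locally and let $\delta>0$. There are $a,\ell$ and $\alpha$ with the following property. Let $\mu$ and $Z_\alpha$ be defined from $A_n^{[\ell]}$, and let $r_n$ be the rank of $A_n^{[\ell]}$. Then for all large $n$
\begin{equation}\label{eq:compare}
e^{-\delta N}\kappa(A_n)\le a^{\alpha r_n}Z_\alpha\le e^{3\delta N}\kappa(A_n),
\end{equation}
and every basis $T$ of $A_n$ satisfies $\mu(T)\ge e^{-4\delta N}/\kappa(A_n)$.
\end{lem}

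\begin{proof}
Choose $q,\alpha\in(0,1)$ with $\log(1+q)\le\delta$ and $\alpha\log(K+1)\le\delta$, and put $a=q^{1/\alpha}$. Choose $\ell$ so that, for large $n$, the number $J$ of replaced vectors satisfies $2J\log(1/q)\le\delta N$.

Let $\dist$ refer to the system $A_n$. By (\ref{eq:dist}), the corresponding function for $A_n^{[\ell]}$ differs from it by at most $2J$. Raising Lemma \ref{lem:det}(1) to the power $\alpha$ gives
\[
e^{-\delta N}q^{\dist(S)}\le a^{\alpha r_n}(\det L_S)^\alpha\le e^{2\delta N}q^{\dist(S)}.
\]
In addition, with $T$ running over the bases of $A_n$,
\[
\kappa(A_n)\le\sum_Sq^{\dist(S)}\le\sum_T\sum_Sq^{|S\triangle T|}=(1+q)^N\kappa(A_n).
\]
These two displays imply (\ref{eq:compare}). The bound on $\mu(T)$ follows from the first display with $S=T$ and from (\ref{eq:compare}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Proposition \ref{prop:local} and Lemma \ref{lem:det}(3), $N^{-1}\log(a^{\alpha r_n}Z_\alpha)$ converges. By (\ref{eq:compare}), the upper and lower limits of $N^{-1}\log\kappa(A_n)$ differ by at most $4\delta$. Since $\delta$ is arbitrary, $\log\kappa$ is estimable.
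\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Assume that $|f|\le1$, that $f$ has radius $R$ and that $\varepsilon<1$. Choose $\ell_0$ so that the limiting proportion of elements within distance $R$ of an element of degree greater than $\ell_0$ is less than $\varepsilon/2$. Put $C=2(\ell_0+1)^R$ and $\beta=\varepsilon/C$. Apply Lemma \ref{lem:compare} with $\delta=\beta^2/4$. Its proof allows us to take $\ell\ge\ell_0$. Define
\[
F(S)=\sum_ef\Big(\big(A_n^{[\ell]}\big)^{[\ell_0]},S,e\Big).
\]
This function is $C$-Lipschitz, and for large $n$ it is within $\varepsilon N$ of $\sum_ef(A_n,S,e)$ for all $S$. It is a sum of local functions of $A_n^{[\ell]}$, so $E_\mu F/N$ tends to some number $y_\varepsilon$ by Proposition \ref{prop:local}. Lemmas \ref{lem:compare} and \ref{lem:entropy}(2) give
\[
P\big(|F(T_n)-E_\mu F|\ge4\varepsilon N\big)\le e^{4\delta N}\cdot2e^{-2\beta^2N}=2e^{-\beta^2N}.
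\]
Outside this event, $N^{-1}\sum_ef(A_n,T_n,e)$ is within $6\varepsilon$ of $y_\varepsilon$ for large $n$. It follows that $|y_\varepsilon-y_{\varepsilon'}|\le6(\varepsilon+\varepsilon')$, so $y_\varepsilon$ has a limit $\langle f\rangle$ as $\varepsilon\to0$. This proves the theorem with $12\varepsilon$ in place of $\varepsilon$ and $c=\beta^2/2$. The constant $\beta$ depends only on $f$, $\varepsilon$ and the local limit. Interlacing two sequences shows that $\langle f\rangle$ depends only on $f$ and the local limit.
\end{proof}

\section{Arboreal complexes}\label{sec:arboreal}

This section contains the proof of Theorem \ref{thm:arboreal}. By Theorem \ref{thm:entropy} we may use any systems that converge to $T_k^d$, and we use the configuration model. We first count the sets which split into a collapsible part and a large core. This decomposition is familiar from random complexes \cite{LP16} and random linear equations \cite{PS16}. The remaining difficulty is to show that bases with a small core are negligible. For this we use the exchange walk and Theorem \ref{thm:limit}.

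Put $m=d+1$, and let $g$ and $u$ be as in Theorem \ref{thm:arboreal}. Then $Q(x)=g(ux)/g(u)$ generates a law on $\{2,\dots,k\}$ with mean $m$. Let $\Psi$ be given by (\ref{eq:Psi}), and set
\[
\theta=1-\frac{(k-m)u}m,\qquad\rho_*=\frac{(k-1)u}{m+du},\qquad\rho_c=\frac{(k-1)(d-1)}{d(k-2)}.
\]
With $\varphi(x)=x\log x$, define for $0\le\rho\le1$
\begin{align*}
\Phi(\rho)={}&\varphi\Big(\frac km\Big)-\varphi\Big(\frac km-1\Big)-\varphi(k)+\rho\log\frac{g(u)}{u^m}+(1-\rho)\log(km)\\
&-2\varphi(\rho)-\varphi(1-\rho)+\varphi(m\rho)+\varphi(k-1-d\rho).
\end{align*}

\begin{claim}\label{claim:calculus}
The number $u$ exists and is unique, and the following hold.
\begin{enumerate}
\item $\max_{[0,1]}\Psi=0$, and $Q'(1-z^d)<m(1-z)$ for all $z<1$ close enough to $1$.
\item $\rho_c<\rho_*<1$ and $\frac{(k-1)d(1-\rho_*)}{k-1-d\rho_*}=d\theta<1$.
\item $\max_{[\rho_c,1]}\Phi=\Phi(\rho_*)=\log\eta_{d,k}<\log\xi_{d,k}$.
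\end{enumerate}
\end{claim}

We abbreviate $\Phi_*=\Phi(\rho_*)$.

\subsection{The configuration model}

Let $n$ be a multiple of $m$. Take $n$ \emph{faces} with $k$ half-edges each and $N=kn/m$ \emph{cells} with $m$ half-edges each. Join the two sets of half-edges by a uniform bijection. This gives a bipartite multigraph $G$, whose edges we call \emph{flags}. We regard $G$ as a system with $K=m^2$: the vector of a cell records its number of flags to each face.

Since the incidence graph of $T_k^d$ is a tree, its cells can be oriented so that all incidence numbers are $+1$. Thus, away from short cycles, the balls of $G$ are those of $T_k^d$.

\begin{claim}\label{claim:cycles}
There are events $\mathcal G_n$ with $\frac1n\log P(\mathcal G_n^c)\to-\infty$ such that every sequence $G_n\in\mathcal G_n$ converges locally to $T_k^d$.
\end{claim}

The degree of a face in a set $S$ of cells is the number of flags joining it to $S$. Put $S_0=S$, and obtain $S_{j+1}$ from $S_j$ by deleting every cell which has a face of degree one in $S_j$. Let $S_\infty=\bigcap_jS_j$. The set $S_j$ is increasing in $S$. For fixed $j$, changing one cell of $S$ changes only a bounded number of cells of $S_j$. Away from short cycles, membership in $S_j$ is a local function.

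\begin{defn}
A \emph{pattern} of density $\rho$ labels each flag as \emph{core}, \emph{matched} or \emph{free}, subject to the following rules.
\begin{enumerate}
\item Exactly $\rho n$ cells have only core flags. They form the core $C$. Another $(1-\rho)n$ cells have one matched flag and $d$ free flags. The remaining cells have only free flags.
\item Exactly $\rho n$ faces have at least two core flags and no matched flag. The other faces have one matched flag and $k-1$ free flags.
\end{enumerate}
The \emph{support} of the pattern is the set of $n$ cells that have a core flag or a matched flag.
\end{defn}

To count patterns, label the half-edges on both sides and multiply by the probability that the bijection respects the labels. The expected number of patterns of density $\rho$ is
\begin{multline}\label{eq:count}
\binom n{\rho n}k^{(1-\rho)n}\,[x^{m\rho n}]g(x)^{\rho n}\cdot\binom Nn\binom n{\rho n}m^{(1-\rho)n}\\
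\cdot\frac{(m\rho n)!\,((1-\rho)n)!\,((k-1-d\rho)n)!}{(kn)!}=e^{n\Phi(\rho)+o(n)}.
\end{multline}
Here we used Stirling's formula and the local limit theorem for the law generated by $Q$.

\subsection{Sets with a large core}

The \emph{$p$-thinning} of a set keeps each of its elements independently with probability $p$.

\begin{lem}\label{lem:lower}
There are $p\in(0,1)$, $\rho_1>\rho_c$, a sequence $\varepsilon_n\to0$ and families $\mathcal N(G)$ of $n$-element sets of cells, with $E|\mathcal N(G)|\ge e^{n\Phi_*-o(n)}$, such that every $S\in\mathcal N(G)$ has the following properties.
\begin{enumerate}
\item $\rk(S)\ge(1-\varepsilon_n)n$ and $|S_\infty|\ge\lfloor\rho_*n\rfloor$.
\item For each $t\le1/\varepsilon_n$, the $p$-thinning $S'$ of $S$ satisfies $|S'_t|\ge(\rho_1-\varepsilon_n)n$ with probability at least $1-\varepsilon_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose uniformly a pair consisting of a configuration and a pattern on it with $|C|=\lfloor\rho_*n\rfloor$, and let $S$ be the support. Given the labels of the half-edges, the three kinds of half-edges are joined by independent uniform bijections. The degrees of the core faces in $C$ are distributed as independent variables with generating function $Q$, conditioned on their sum being equal to its mean. No core cell is ever deleted, so $C\subset S_\infty$.

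\emph{The rank.} The core converges locally in probability to the same Galton--Watson limit as the model in Theorem \ref{thm:rank}. By that theorem, Claim \ref{claim:calculus}(1) and Lemma \ref{lem:det}(3), $\rk(C)=|C|-o(n)$ with high probability.

For a matched face $\sigma$, let $\tau(\sigma)$ be the cell at the other end of its matched flag. Draw an arrow $\sigma\to\sigma'$ between matched faces whenever a free flag joins $\sigma$ to $\tau(\sigma')$. The forward exploration of the arrows converges to a branching process with offspring law $\mathrm{Bin}\big(k-1,\frac{d(1-\rho_*)}{k-1-d\rho_*}\big)$. By Claim \ref{claim:calculus}(2) this process is subcritical. Let $W$ be the set of matched faces from which no directed cycle or loop can be reached. With high probability $W$ contains all but $o(n)$ matched faces.

The submatrix with rows $W$ and columns $\tau(W)$ is triangular in a suitable order, with ones on the diagonal. The vectors of $C$ vanish on $W$. Hence $\rk(S)\ge|W|+\rk(C)=n-o(n)$. Induction along the arrows also shows that every cell of $\tau(W)$ is eventually deleted. Thus, with high probability,
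\begin{equation}\label{eq:core}
|S_\infty\setminus C|=o(n).
\end{equation}

\emph{Thinning.} By Claim \ref{claim:calculus}, we can choose $z<1$ and then $p<1$ such that
\[
Q'(1-pz^d)\le m(1-z),\qquad\rho_1:=\rho_*pz^m>\rho_c .
\]
Put $z_0=1$ and $z_{j+1}=1-Q'(1-pz_j^d)/m$. By induction $z_j\ge z$ for all $j$. In the limit of the core, the number of further cells at a face has generating function $Q'/m$. So $z_j$ is the probability that a face, reached from a cell, starts a subtree of $j$ generations in which every face is followed by a retained cell. A retained cell survives $t$ rounds if each of its $m$ faces starts such a subtree with $j=t$. By monotonicity, for each fixed $t$ and with high probability,
\[
|S'_t|\ge(\rho_*pz_t^m-o(1))n\ge(\rho_1-o(1))n .
\]

\emph{From patterns to sets.} If $\varepsilon_n\to0$ slowly enough, then a $1-o(1)$ proportion of the pairs satisfy (1), (2) and $|S_\infty\setminus C|\le\varepsilon_nn$. Call these patterns typical, and let $\mathcal N(G)$ be the family of their supports. In view of (\ref{eq:count}), it remains to show that a set $S$ supports at most $e^{o(n)}$ typical patterns.

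We claim that if a face $\sigma$ has degree one in $S_j$, then its flag to $S_j$ is matched in every pattern with support $S$. The face $\sigma$ is matched, since $C\subset S_j$. Suppose that $\tau(\sigma)$ was deleted in an earlier round. By induction on $j$, the deletion was caused by its matched flag, so $\sigma$ would now have degree zero. Hence $\tau(\sigma)\in S_j$, which proves the claim.

Thus $S$ determines the matched flags of all cells in $S\setminus S_\infty$. By (\ref{eq:core}), a typical pattern has only $o(n)$ other matched flags. The support and the matched flags determine the pattern, so the bound follows.
\end{proof}

Let $\mathcal K_t(G)$ be the family of independent sets $T$ with $|T|\ge(1-\frac1t)n$ and $|T_t|\ge\rho_cn$.

\begin{lem}\label{lem:upper}
For every $\varepsilon>0$ there is $t$ such that $E|\mathcal K_t(G)|\le e^{(\Phi_*+\varepsilon)n}$ for all large $n$.
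\end{lem}

\begin{proof}
Let $T\in\mathcal K_t(G)$. Since $|T|\le n$, there is $j<t$ with $|T_j\setminus T_{j+1}|\le n/t$. Label the flags of $C=T_j$ as core. For each cell of $T\setminus C$, label as matched one flag to a face which had degree one when the cell was deleted. Label all other flags as free. Note that $|C|\ge\rho_cn$.

The matched flags lead to distinct faces, and these faces have degree zero in $C$. Since $C$ is independent, at least $|C|$ faces have positive degree in $C$. So at most $n-|T|\le n/t$ faces have only free flags. At most $mn/t$ faces have exactly one core flag, by the choice of $j$. The labeling therefore obeys the rules of a pattern up to $O(n/t)$ exceptions, and it determines $T$.

Record how many cells and faces there are of each type, where the type is the number of flags carrying each label. There are polynomially many possible records. As in (\ref{eq:count}), the expected number of labelings with a given record is a product of factorials and powers. Its exponential rate is a continuous function of the type frequencies. As $t\to\infty$, every limit point of the possible frequencies is that of a pattern of some density $\rho\in[\rho_c,1]$, where the rate is at most $\Phi(\rho)$. The lemma follows from compactness and Claim \ref{claim:calculus}(3).
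\end{proof}

\subsection{Finding the entropy}

\begin{proof}[Proof of Theorem \ref{thm:arboreal}]
By Theorem \ref{thm:entropy}, $\frac1n\log\kappa(G_n)$ tends to the same limit $h$ for all sequences $G_n\in\mathcal G_n$, and it suffices to prove that $h=\Phi_*$. By Theorem \ref{thm:limit}, for a uniform basis $T$ of $G_n$ the ratio $|T_j|/n$ tends in probability to a constant $y_j$, again the same for all such sequences.

Fix $\varepsilon>0$ and take $t$ from Lemma \ref{lem:upper}. Since $|\mathcal N(G)|\le2^N$, the complement of $\mathcal G_n$ contributes a negligible amount to $E|\mathcal N(G)|$. Comparing expectations, we find for all large $n$ a configuration $G_n\in\mathcal G_n$ with
\begin{equation}\label{eq:choice}
|\mathcal N|\ge e^{(\Phi_*-\varepsilon)n}+e^{-2\varepsilon n}|\mathcal K_t|.
\end{equation}

\emph{The lower bound.} By (\ref{eq:dist}) and Lemma \ref{lem:lower}(1), each $S\in\mathcal N$ is within distance $o(n)$ of a basis $T(S)$. The map $S\mapsto T(S)$ is at most $e^{o(n)}$-to-one. Hence $h\ge\Phi_*-\varepsilon$. We also see that $G_n$ has rank $n-o(n)$. By Lemma \ref{lem:det}(3), the same is true for every sequence in $\mathcal G_n$.

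\emph{Most bases have a large core.} Let $\nu_0$ be the law of $T(S)$ for a uniform $S\in\mathcal N$, so that $H(\nu_0)\ge\log|\mathcal N|-o(n)$. Starting from $\nu_0$, run the exchange walk of the uniform measure $\pi$ on bases in continuous time, with each element of the current basis deleted at rate one. Let $\nu$ be the law at time $\log(1/p)$. By Theorem \ref{thm:mlsi}, the relative entropy decays at least at rate one. Thus $\KL(\nu\|\pi)\le p\KL(\nu_0\|\pi)$, that is,
\[
H(\nu)\ge pH(\nu_0)+(1-p)\log\kappa(G_n).
\]
The elements that were never deleted form a $p$-thinning of $T(S)$. By Lemma \ref{lem:lower}(2) and monotonicity, a sample from $\nu$ belongs to $\mathcal K_t$ with high probability. Together with (\ref{eq:choice}) this gives
\[
H(\nu)\le\log|\mathcal K_t|+o(n)\le\log|\mathcal N|+2\varepsilon n+o(n).
\]
Combining the two estimates,
\[
\log\kappa(G_n)-\log|\mathcal N|\le\frac{2\varepsilon n}{1-p}+o(n).
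\]
So for large $n$ the bases $T(S)$ make up a proportion at least $e^{-3\varepsilon n/(1-p)}$ of all bases. For fixed $j$, each of them satisfies $|T(S)_j|\ge(\rho_*-o(1))n$.

Suppose that $y_j<\rho_*$ for some $j$. Then Theorem \ref{thm:limit} bounds this proportion by $e^{-cn}$, with $c>0$ independent of the sequence $G_n$ and hence of $\varepsilon$. For small $\varepsilon$ this is a contradiction. Therefore $y_j\ge\rho_*>\rho_c$ for every $j$.

\emph{The upper bound.} It follows that for large $n$, every $G\in\mathcal G_n$ has at least half of its bases in $\mathcal K_t(G)$. Taking expectations and using Lemma \ref{lem:upper} gives $h\le\Phi_*+\varepsilon$.

Since $\varepsilon$ is arbitrary, $h=\Phi_*$. Claim \ref{claim:calculus}(3) completes the proof.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Claim \ref{claim:calculus}]
The function $xg'(x)/g(x)$ increases strictly from $2$ to $k$ on $(0,\infty)$. Since $2<m<k$, the number $u$ exists and is unique. Put $B=(1+u)^{k-1}-1=g'(u)/k$. Substituting $g(u)=ug'(u)/m$ into the identity $(1+u)g'(u)-kg(u)=k(k-1)u$ gives
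\begin{equation}\label{eq:theta}
\theta=\frac{(k-1)u}B>0 .
\end{equation}

(1) We have $Q'(x)/m=((1+ux)^{k-1}-1)/B$ and
\[
\Psi'(z)=dz^{d-1}\big(m(1-z)-Q'(1-z^d)\big).
\]
So on $(0,1)$ the derivative $\Psi'$ has the sign of
\[
\psi(z)=\big(1+B(1-z)\big)^{\frac1{k-1}}-1-u(1-z^d).
\]
The function $\psi$ vanishes at $0$ and $1$. It also vanishes at an interior point, because $\Psi(0)=\Psi(1)=0$. Hence $\psi'$ has two zeros $z_1<z_2$ in $(0,1)$. Now $\psi'$ has the sign of
\[
z^{d-1}\big(1+B(1-z)\big)^{\frac{k-2}{k-1}}-\frac B{(k-1)du},
\]
and the first term is strictly log-concave. Therefore $\psi'$ is negative on $(0,z_1)$, positive on $(z_1,z_2)$ and negative on $(z_2,1]$. It follows that $\psi$, and with it $\Psi'$, is first negative and then positive on $(0,1)$. This gives both assertions of (1).

(2) By (\ref{eq:theta}), $\psi'(1)=\frac B{k-1}(d\theta-1)$, so $d\theta<1$. The function $w(\rho)=m\rho/(k-1-d\rho)$ is increasing, with
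\[
w(\rho_*)=u,\qquad w(\rho_c)=\frac{m(d-1)}{d(k-m)}.
\]
The inequality $d\theta<1$ is equivalent to $u>w(\rho_c)$, so $\rho_*>\rho_c$. The remaining assertions follow from
\begin{equation}\label{eq:rho}
1-\rho_*=\frac{m\theta}{m+du},\qquad k-1-d\rho_*=\frac{m(k-1)}{m+du}.
\end{equation}

(3) Differentiation gives, with $w=w(\rho)$,
\[
e^{\Phi'(\rho)}=\frac{g(u)}{u^m}\cdot\frac{m^d\rho^{d-1}(1-\rho)}{k(k-1-d\rho)^d}=\frac{g(u)}{k(k-1)u^m}\,w^{d-1}\big(m-(k-m)w\big).
\]
The right side decreases for $w\ge w(\rho_c)$. At $w=u$ it equals $1$, by (\ref{eq:theta}) and $mg(u)=kuB$. Hence $\rho_*$ maximizes $\Phi$ on $[\rho_c,1]$. A direct calculation shows that
\[
\Phi(\rho)-\rho\Phi'(\rho)=\log\xi_{d,k}+(k-1)\log\Big(1-\frac{d\rho}{k-1}\Big)-\log(1-\rho).
\]
Together with (\ref{eq:rho}) this gives $\Phi(\rho_*)=\log\eta_{d,k}$.

Finally let $f(x)=\theta(1+ux)^{k-2}$, so that $\xi_{d,k}/\eta_{d,k}=f(d/m)$. By (\ref{eq:theta}), $f$ is a probability density on $[0,1]$. Taylor's formula gives $\int_0^1(1-x)f(x)\,dx=g(u)/(ug'(u))=1/m$, so the mean of $f$ is $d/m$. Since $\log f$ is strictly concave, Jensen's inequality yields
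\[
\log f(d/m)>\int_0^1f\log f\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:cycles}]
Fix $R$. Suppose that more than $n/R$ cells are within distance $R$ of a cycle of $G$ of length at most $R$. Since the degrees are bounded, $G$ then contains $j=\lfloor\delta n\rfloor$ disjoint cycles of length at most $R$, for some $\delta=\delta(R)>0$. We may assume that $jR\le kn/2$.

For each $i\le R$ there are $O(n^i)$ potential cycles of length $i$. Any prescribed set of $s\le kn/2$ flags is present with probability at most $(2/(kn))^s$. So the expected number of unordered families of $j$ disjoint short cycles is at most $C^j/j!$ for a constant $C=C(R)$. This decays faster than any exponential in $n$. The claim follows by letting $R$ tend to infinity slowly with $n$.
\end{proof}

\end{document}
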